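# A tight (3/2+ε)-approximation for Strip Packing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time $(3/2+\varepsilon)$-approximation algorithm for two-dimensional Strip Packing, for every fixed $\varepsilon>0$. The best previous ratio was $5/3+\varepsilon$, and no ratio below $3/2$ is possible unless P = NP. The proof uses the mountain–valley decomposition that Gálvez, Grandoni, Jabal Ameli and Khodamoradi introduced for Demand Strip Packing. We apply it to geometric packings, with a height threshold that depends on the packing.

## 1. Introduction

In Strip Packing we are given rectangles, called *items*, with rational widths $w_i\in(0,1]$ and heights $h_i>0$. They must be packed into the strip $[0,1]\times[0,\infty)$, axis-parallel, without rotation and with disjoint interiors. The goal is to minimize the height used. We write OPT for the minimum.

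**Previous results.** A reduction from Partition rules out any ratio below $3/2$ unless P = NP. The known polynomial-time ratios are:

| Ratio | Authors |
|---|---|
| 3 | Baker, Coffman and Rivest [1] |
| 2.7 | Coffman, Garey, Johnson and Tarjan [2] |
| 2.5 | Sleator [13] |
| 2 | Schiermeyer [12]; Steinberg [14] |
| 1.9396 | Harren and van Stee [8] |
| $5/3+\varepsilon$ | Harren, Jansen, Prädel and van Stee [7] |

The last bound dates from 2011 and is still the one cited in December 2026 [11]. The ratio $3/2+\varepsilon$ was known for *skewed* instances, in which no item is large in both dimensions [5]. In pseudo-polynomial time, $5/4+\varepsilon$ is achievable [9].

Demand Strip Packing is the relaxation in which items may be sliced vertically. For it, Gálvez et al. [6] obtained the ratio $5/3+\varepsilon$, and Eberle, Hommelsheim, Rau and Walzer [3] obtained $3/2+\varepsilon$. These algorithms do not produce geometric packings. Both [3] and [5] raise the question of reaching $3/2+\varepsilon$ for Strip Packing itself. We answer it.

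**Theorem 1.** For every fixed $\varepsilon>0$, there is a polynomial-time algorithm that packs any Strip Packing instance into height at most $(3/2+\varepsilon)\,\mathrm{OPT}$.

**Ideas from earlier work.** As in [7], a knapsack approximation scheme packs all items except a set of tiny area. The difficulty is that the leftover items may be tall. One remedy is to reserve a thin empty slot for them [7]. Another is to place the tall items side by side, so that they can be glued into a few rectangles that are never left over.

The second remedy is the key idea of [6, Section 4.1]. One removes the items that share a column with a tall item. What remains falls apart into the tall items (the *valleys*) and the pieces between them (the *mountains*), and these can be permuted freely. For the demand problem, [3] shows that one of the two remedies always works.

**What is new.** We use both remedies at once, with an adaptive threshold between them. The following sketch ignores error terms.

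Take a packing of height 1 and select items in order of decreasing height. Suppose that everything below a selected item lies in the band $0\le y\le \ell$, and everything above a selected item lies in the band $1-u\le y\le1$. Stop when the next item has height at most $1/2+\max(\ell,u)$.

1. This stopping rule preserves $\ell+u\le 1/2$. So both bands can be moved to the top, and the selected items can be glued.
2. Removing the bands leaves a notch of depth $\max(\ell,u)$. By permuting the mountains, we move the notch to the wall.
3. The bands can be made slightly narrower. The height this costs is saved in the rest of the packing.

The notch and the space beside the bands form a slot of height $1/2+\max(\ell,u)$. This is high enough for every item that was not selected.

**Cited tools.** The proof relies on only two published results.

**Theorem A** (Jansen and Solis-Oba [10]; see also [4, Appendix F]). Fix $\eta>0$. Given rectangles with positive profits and a box of size $1\times R$, one can in polynomial time pack a subset into a box of size $1\times(1+\eta)R$, without rotations. Its profit is at least $1-\eta$ times the maximum profit that fits into the original box.

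**Theorem B** (Next-Fit Decreasing Height [2]). Any set $X$ of items can be packed in polynomial time into height at most $2\,\mathrm{area}(X)+\max_{i\in X}h_i$.

## 2. The structure theorem and the algorithm

Let $\varepsilon=1/m$, where $m\ge10$ is an even integer, and let $\Gamma=\{0,\varepsilon,2\varepsilon,\dots,1\}$. To *round* a number means to round it up to a multiple of $\varepsilon$. Define

$$\omega_0=\varepsilon^6,\qquad \omega_{j+1}=\omega_j^3,\qquad \Omega=\{\omega_j:0\le j<m^5\}.$$

For a *scale* $\omega\in\Omega$, put

$$\sigma=\frac{\varepsilon\omega}{2},\qquad \delta=\frac{\sigma}{5},\qquad \lambda=\frac{\delta\omega}{40}=\frac{\varepsilon\omega^2}{400},\qquad \nu=\omega^3 .$$

Since $\omega\le\varepsilon^2/10^4$, we have

$$8\nu\le\varepsilon\lambda\qquad\text{and}\qquad 8\nu+\lambda+3\delta\le\sigma. \tag{1}$$

Let $I$ be a set of items of height at most 1. Let $\omega\in\Omega$, and let $\theta\in\Gamma$ with $\theta\ge1/2$. We obtain the instance $I(\omega,\theta)$ from $I$ by two changes.

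- For each $t\in\Gamma$ with $t>\theta$, take all items of rounded height $t$ and width at most $1/2$. If there are any, replace them by one *block*, whose height is $t$ and whose width is their total width.
- Add one rectangle of width $\lambda$ and height $\theta$, called the *slot*.

**Theorem 2 (structure).** Suppose $I$ can be packed into the unit square. Then there are $\omega\in\Omega$, $\theta\in\Gamma\cap[1/2,1]$ and $Z\subseteq I$ such that:

- all items of $Z$ have height at most $\theta$, and $\mathrm{area}(Z)\le6\nu$;
- $I(\omega,\theta)\setminus Z$ can be packed into a box of size $1\times(3/2+7\varepsilon)$.

**Proof of Theorem 1 from Theorem 2.** Let $T_0=\max(\mathrm{area}(I),\max_i h_i)$. By Theorem B, $T_0\le \mathrm{OPT}\le3T_0$. Hence one of the values $T=(1+j\varepsilon)T_0$, for $0\le j\le2m$, satisfies $\mathrm{OPT}\le T\le(1+\varepsilon)\mathrm{OPT}$.

We try all triples $(T,\omega,\theta)$. Their number depends only on $\varepsilon$. For each triple we divide all heights by $T$ and run the procedure below. We discard the runs that fail and return the best packing found. It suffices to analyze the run with the correct $T$ and with $\omega,\theta$ as in Theorem 2.

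Call the blocks, the slot and all other rectangles of $I(\omega,\theta)$ of height greater than $\theta$ *mandatory*. At most one item has both sides greater than $1/2$, so there are at most $m/2+2$ mandatory rectangles. Give each of them profit 1, and give every other item a profit equal to its area. The total profit $\Pi$ is at most $m/2+3\le m$.

By Theorem 2, profit at least $\Pi-6\nu$ fits into height $3/2+7\varepsilon$. Apply Theorem A with $\eta=\varepsilon\nu$. It returns a packing of height at most $3/2+8\varepsilon$ and profit at least

$$(1-\eta)(\Pi-6\nu)\ge\Pi-7\nu .$$

Since $7\nu<1$, all mandatory rectangles are packed. The unpacked items have height at most $\theta$ and total area at most $7\nu$.

Replace each block by its items. The unpacked items of height greater than $\varepsilon$ have total width at most $7\nu/\varepsilon\le\lambda$, so they fit side by side in the slot. By Theorem B, the other unpacked items fit on top, in additional height $14\nu+\varepsilon\le2\varepsilon$.

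In the original units, the total height is at most

$$(3/2+10\varepsilon)\,T\le(3/2+13\varepsilon)\,\mathrm{OPT}.$$

Rescaling $\varepsilon$ gives the theorem. ∎

The rest of the paper proves Theorem 2. This is purely an existence statement, so none of its steps needs to be efficient.

## 3. Making a band narrower

In a given packing, the *shadow* of an item is its open projection onto the $x$-axis. We write $|C|$ for the length of a set $C\subseteq\mathbb R$.

**Lemma 3.** Let $X$ be a set of items of width at most $1-\sigma$, packed in $[0,1]\times[0,\ell]$ with $\ell\le1$. Let $C\subseteq[0,1]$ be a finite union of open intervals with $|C|\ge\omega$, and let $c\ge0$. Suppose that every item whose shadow meets $C$ lies in $[0,1]\times[0,c]$. Then $X$ can be packed into a box of size $(1-\sigma)\times(\ell+c+\varepsilon)$.

*Proof.* We have $|C\cap[\sigma,1]|\ge\omega/2$. Split $[\sigma,1]$ into $m$ consecutive intervals, each containing length at least $\varepsilon\omega/2=\sigma$ of $C$.

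The items whose shadows contain the point $\sigma$ have total height at most 1. So for one of the $m$ intervals, say $[p,q]$, those among them with right end in $(p,q]$ have total height at most $\varepsilon$. Call this set $X_0$. Let $X_1$ consist of the other items of $X$ whose shadows meet $C'=C\cap(p,q)$, and let $X_2$ be the rest. We pack the three sets separately.

The items of $X_0$ can be stacked in a box of size $(1-\sigma)\times\varepsilon$.

The shadows of the items of $X_2$ avoid $C'$. Deleting the columns over $C'$ packs $X_2$ into a box of size $(1-\sigma)\times\ell$.

The items of $X_1$ lie in $[0,1]\times[0,c]$. Consider one whose left end is less than $\sigma$. Its right end exceeds $p\ge\sigma$, and it is not in $X_0$, so its shadow contains $(p,q)$. Every shadow of an item of $X_1$ meets $(p,q)$, so no other item of $X_1$ overlaps its $y$-range. We can therefore slide it horizontally until its left end is $\sigma$. After doing this for all such items, $X_1$ lies in $[\sigma,1]\times[0,c]$.

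Stack the three boxes. ∎

## 4. Proof of the structure theorem

Fix a packing of $I$ in the unit square, and let $y_i$ be the bottom coordinate of item $i$. Shadows always refer to this packing. We say that $i$ is *below* $j$, and $j$ is *above* $i$, if their shadows intersect and $y_i<y_j$.

An item is *tall* if $h_i>1/2$. All tall items cross the line $y=1/2$, so their shadows are pairwise disjoint. Note also that if a set of items has area $A$, then the union of their shadows has length at least $A$.

### 4.1 Removing items of almost full width

Put $K=m^4$. The items wider than $1/2$ have total height at most 1. Hence there is $d\in\{0,\dots,m-1\}$ for which the set

$$E=\{i:\ 1-\omega_{dK}<w_i\le1-\omega_{(d+1)K}\}$$

has total height at most $\varepsilon$. Define

$$\rho=\omega_{(d+1)K},\qquad W=\{i:w_i>1-\rho\},\qquad J=I\setminus(E\cup W).$$

We will choose the scale $\omega=\omega_j$ with $dK\le j<(d+1)K$. For any such choice, $\rho\le\nu$ and all items of $J$ have width at most $1-\sigma$. All items of width at most $1/2$ belong to $J$.

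The open $y$-ranges of the items of $W$ are pairwise disjoint. Let $Y$ be their union, and put $V=|Y|$ and $H=1-V$.

Call an item of $J$ a *wall item* if its open $y$-range meets $Y$. Its shadow then lies in $[0,\rho]$ or in $[1-\rho,1]$. So the wall items have total area at most $2\nu$.

We measure vertical positions with the rows in $Y$ deleted. Let $\varphi(y)=|[0,y]\setminus Y|$, and for $i\in J$ put

$$\beta_i=\varphi(y_i),\qquad \tau_i=\varphi(y_i+h_i).$$

These numbers lie in $[0,H]$ and have the following properties.

- **(F1)** If $i$ is below $j$, then $\tau_i\le\beta_j$.
- **(F2)** If $i$ is not a wall item, then $\tau_i-\beta_i=h_i$.
- **(F3)** $\beta_i\le y_i$ and $H-\tau_i\le1-y_i-h_i$.

By (F1) and (F2), moving each non-wall item $i\in J$ vertically to bottom coordinate $\beta_i$ packs these items into $[0,1]\times[0,H]$. We call this the *compressed packing*.

### 4.2 The case $V\ge1/2$

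This case uses an L-shaped arrangement, as in [5]. Take $\omega=\omega_{dK}$ and $\theta=1/2$. Let $Z$ be the set of wall items that are not tall.

Every tall item of $J$ is a wall item, because $h_i+V>1$. Thus the blocks consist exactly of the tall wall items, and their total width is at most $2\rho$.

Stack $W$ on the floor against the right wall, with the widest item lowest. Place the blocks side by side from the left wall, in order of decreasing height, with their tops at $3/2+\varepsilon$.

We check that these do not overlap. Consider the block of height $t\ge1/2+\varepsilon$, and let $x=s$ be its right edge. The items in this block and the earlier blocks have total width $s$ and heights greater than $t-\varepsilon$. In the original packing, each of them crosses every row in $[1-t+\varepsilon,\ t-\varepsilon]$. The items of $W$ wider than $1-s$ must avoid these rows, so their total height is at most

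$$2(1-t+\varepsilon)\le3/2+\varepsilon-t .$$

The right-hand side is the bottom coordinate of the block, so there is no overlap.

Apply Lemma 3 to the compressed packing, with $C=(0,1)$ and $\ell=c=H$. It places the non-wall items of $J$ in $[\sigma,1]\times[V,V+2H+\varepsilon]$, where $V+2H=2-V\le3/2$. Put the slot at $[2\rho,2\rho+\lambda]\times[1,3/2]$, which is free by (1). Finally, stack $E$ on top. The total height is at most $3/2+2\varepsilon$.

**From now on we assume $V<1/2$, so that $H>1/2$.**

### 4.3 Choosing the scale and the threshold

Partition the tall items of $J$ into nonempty groups $G_1,\dots,G_r$ according to the pair (rounded $h_i$, rounded $y_i$). There are $r\le m^2$ groups. Write $(t_j,z_j)$ for the pair of $G_j$, and number the groups so that $t_1\ge\dots\ge t_r$. Put $t_{r+1}=1/2$, and let $S_k=G_1\cup\dots\cup G_k$ for $0\le k\le r$.

For $0\le k\le r$ and $s,t\in\Gamma$, define the *test sets*

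$$\begin{aligned}
L(k,t)&=\{\text{non-wall } i\in J:\ i\text{ is below an item of }S_k,\ \ \tau_i>t\},\\
U(k,t)&=\{\text{non-wall } i\in J:\ i\text{ is above an item of }S_k,\ \ \beta_i<H-t\},\\
P(s,t)&=\{i\in J:\ \beta_i<s,\ \ \tau_i>t\},\\
P'(s,t)&=\{i\in J:\ \tau_i>H-s,\ \ \beta_i<H-t\}.
\end{aligned}$$

They do not depend on the scale, and there are at most $2(m^2+1)(m+1)+2(m+1)^2<K$ of them. So for some $j$ with $dK\le j<(d+1)K$, no test set has its area in $(\omega_{j+1},\omega_j)$. Fix $\omega=\omega_j$, and call a set of items *negligible* if its area is at most $\nu$. Then

$$\text{every test set is negligible or has area at least }\omega. \tag{2}$$

Let $\ell_k$ be the least $t\in\Gamma$ for which $L(k,t)$ is negligible. Define $u_k$ in the same way from $U(k,t)$. Clearly $\ell_0=u_0=0$. By (F1) and (F3), the sets $L(k,1/2)$ and $U(k,1/2)$ are empty, so $\ell_k,u_k\le1/2$.

**Stopping rule.** Let $k\ge0$ be the least index with

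$$t_{k+1}\le\tfrac12+\max(\ell_k,u_k).$$

It exists because $t_{r+1}=1/2$.

**Lemma 4.** $\ell_k+u_k\le1/2+\varepsilon$.

*Proof.* We show $\ell_j+u_j\le1/2+\varepsilon$ for all $j\le k$, by induction. The case $j=0$ is clear.

Let $1\le j\le k$, and put $z_j'=1-z_j-t_j+2\varepsilon$. Every $g\in G_j$ satisfies $0\le y_g\le z_j$ and $0\le 1-y_g-h_g\le z_j'$. Also

$$z_j+z_j'=1-t_j+2\varepsilon\le\tfrac12+\varepsilon. \tag{3}$$

In particular $z_j,z_j'\in\Gamma$. By (F1) and (F3), an item $i\in J$ below an item of $G_j$ has $\tau_i\le z_j$. Likewise, one above an item of $G_j$ has $\beta_i\ge H-z_j'$. Therefore

$$\ell_j\le\max(\ell_{j-1},z_j),\qquad u_j\le\max(u_{j-1},z_j').$$

The rule did not stop at $j-1$, and all the numbers involved are multiples of $\varepsilon$. Hence

$$\max(\ell_{j-1},u_{j-1})\le t_j-\tfrac12-\varepsilon .$$

It remains to bound four sums. The sum $\ell_{j-1}+u_{j-1}$ is bounded by induction, and $z_j+z_j'$ is bounded by (3). Each of $\ell_{j-1}+z_j'$ and $z_j+u_{j-1}$ is at most

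$$\left(t_j-\tfrac12-\varepsilon\right)+(1-t_j+2\varepsilon)=\tfrac12+\varepsilon. \qquad ∎$$

Put $S=S_k$, $\ell=\ell_k$, $u=u_k$ and $\theta=t_{k+1}$. The groups play no further role. Reflecting the packing top to bottom exchanges $L(k,\cdot)$ with $U(k,\cdot)$, and $P$ with $P'$. So we may assume $\ell\ge u$. We then have

$$u\le\ell\le\tfrac12,\qquad \ell+u\le\tfrac12+\varepsilon,\qquad \theta\le\tfrac12+\ell. \tag{4}$$

Every item of $J\setminus S$ has height at most $\theta$. In particular, all items that form blocks belong to $S$.

### 4.4 The two bands

Let $b$ be the largest $s\in\Gamma\cap[0,\ell]$ for which $P(s,\ell)$ is negligible. Let $a$ be the largest $s\in\Gamma\cap[0,u]$ for which $P'(s,u)$ is negligible. Both exist, since these sets are empty for $s=0$.

Call an item *exceptional* if it is a wall item or belongs to $P(b,\ell)\cup P'(a,u)$. The exceptional items have total area at most $4\nu$. Consequently,

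$$\text{the exceptional tall items have total width at most }8\nu. \tag{5}$$

Partition $J\setminus S$ into four sets:

- The *lower band* $\mathcal L$ consists of the non-wall items with $\tau_i\le\ell$.
- The *upper band* $\mathcal U$ consists of the other non-wall items with $\beta_i\ge H-u$.
- $M$ consists of the remaining items that are not exceptional and whose shadows meet no shadow of an item of $S$.
- $Z$ consists of all other items.

An item of $Z$ that is not exceptional lies below or above an item of $S$, and it is in neither band. So it belongs to $L(k,\ell)\cup U(k,u)$. Thus $\mathrm{area}(Z)\le6\nu$. All items of $Z$ have height at most $\theta$, as Theorem 2 requires.

Every non-exceptional item $i\in M\cup S$ satisfies

$$\tau_i>\ell,\qquad \beta_i<H-u,\qquad b\le\beta_i<\tau_i\le H-a. \tag{6}$$

For $i\in M$, the first two inequalities hold by definition. For $i\in S$, they follow from $\tau_i-\beta_i>1/2\ge\ell,u$. The last part then follows because $i\notin P(b,\ell)\cup P'(a,u)$.

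**Lemma 5.** $\mathcal L\cup\mathcal U$ can be packed into a box of size $(1-\sigma)\times(\ell+u+a+b+4\varepsilon)$.

*Proof.* In the compressed packing, $\mathcal L$ lies in $[0,1]\times[0,\ell]$. We apply Lemma 3 with $c=b+\varepsilon$. If $b=\ell$, we can take $C=(0,1)$.

If $b<\ell$, then $P(b+\varepsilon,\ell)$ has area at least $\omega$, by (2) and the maximality of $b$. Let $C$ be the union of the shadows of its items, so $|C|\ge\omega$. Suppose the shadow of $i\in\mathcal L$ meets that of $j\in P(b+\varepsilon,\ell)$. Since $\tau_j>\ell\ge\tau_i$, (F1) shows that $i$ is below $j$. Hence $\tau_i\le\beta_j<b+\varepsilon$, as Lemma 3 requires.

In both cases, $\mathcal L$ fits into a box of size $(1-\sigma)\times(\ell+b+2\varepsilon)$. The reflected argument packs $\mathcal U$ into a box of size $(1-\sigma)\times(u+a+2\varepsilon)$. Stack the two boxes. ∎

### 4.5 Permuting the mountains

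Put

$$Q=H-a-b+\varepsilon .$$

This is positive, because $H>1/2$ and $a+b\le1/2+\varepsilon$. By (6), every non-exceptional item of $M\cup S$ has rounded height at most $Q$.

Call an item of $S$ a *pole* if its rounded height exceeds $Q$. Poles are exceptional, so their total width $\pi$ is at most $8\nu$ by (5). Let $S'$ be $S$ without the poles. The items of a block share one rounded height, so they are either all poles or all in $S'$.

A *sorted row* of tall items places them side by side on a common base, each enlarged to its rounded height. They are ordered by nondecreasing rounded height, with ties broken by nondecreasing width. If a sorted row contains all items of a block, these items are consecutive and form exactly that block.

**Lemma 6.** There is a set $M'\subseteq M$ with the following properties.

1. $M'$ can be packed into a box of size $3\delta\times\frac12$.
2. $S'\cup(M\setminus M')$ can be packed into $[0,1-\pi]\times[0,Q]$ so that $S'$ lies in one sorted row and the region $(0,\lambda)\times(H-\ell+2\varepsilon,\infty)$ is empty.

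*Proof.* Remove the closed shadows of the items of $S$ from $(0,1)$. Call the remaining open intervals *mountains*. The shadow of each item of $M$ lies in a single mountain.

Turn each mountain into a rigid piece of height $Q$, as follows. Each of its items $i\in M$ keeps its horizontal position within the mountain and gets the $y$-range

$$[H-a-\tau_i,\ H-a-\beta_i].$$

This is the compressed packing turned upside down, and by (6) the range lies in $[0,Q]$.

The mountains and the items of $S'$ have total width $1-\pi$. So the pieces and a sorted row of $S'$ fit side by side in $[0,1-\pi]\times[0,Q]$, in any order. Each piece may also be mirrored left to right.

If $\ell=0$, then $Q\le H-\ell+2\varepsilon$. Any order then works, with $M'=\emptyset$.

Assume $\ell>0$. By (2) and the minimality of $\ell$, the set

$$X=L(k,\ell-\varepsilon)\setminus L(k,\ell)$$

has area at least $\omega-\nu\ge\omega/2$. Every $i\in X$ satisfies $\ell-\varepsilon<\tau_i\le\ell$. Let $N$ be the union of the shadows of the items of $X$, so $|N|\ge\omega/2$. We need two facts about $N$.

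**(N1)** *Let $j\in M\cup S$ be a non-exceptional item whose shadow meets $N$. Then its rounded height is less than $H-\ell+2\varepsilon$. If $j\in M$, its top in its piece is less than $H-\ell+\varepsilon$.*

Indeed, the shadow of $j$ meets that of some $i\in X$. By (6), $\tau_j>\ell\ge\tau_i$, so $j$ is above $i$ and $\beta_j\ge\tau_i>\ell-\varepsilon$. Both $h_j$ and $H-a-\beta_j$ are at most $H-\beta_j<H-\ell+\varepsilon$.

**(N2)** *The intersection of $N$ with a mountain is the union of an initial and a final segment of that mountain, either of which may be empty.*

Indeed, the shadow of each item of $X$ is an interval that meets the shadow of an item of $S$. It therefore contains a point outside the mountain.

We distinguish two cases.

*Case A: some mountain has an initial or final segment of length $\lambda$ contained in $N$.*

Place its piece first, mirrored if necessary, so that this segment becomes $(0,\lambda)$. Place the other pieces and the sorted row after it. By (N1), the required region is empty. Take $M'=\emptyset$.

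*Case B: there is no such mountain.*

By (N2), every mountain contains length at most $2\lambda$ of $N$. Cover $[0,1]$ by at most $2/\delta$ intervals of length $\delta$. One of them, $D$, satisfies

$$|N\cap D|\ge\delta\omega/4=10\lambda .$$

Call a mountain *inner* if it is contained in $D$. At most two other mountains meet $D$. Therefore

$$\text{the inner mountains and the shadows of }S\text{ cover length at least }6\lambda\text{ of }N. \tag{7}$$

Among the items of $M$ in inner mountains, let $F$ be the tall ones and let $M'$ be the others.

In the original packing, $M'$ lies in $D\times[0,1]$. Split it into the items in the lower half, the items in the upper half, and the items crossing $y=1/2$. The crossing items have disjoint shadows and height at most $1/2$. So each of the three parts fits into a box of size $\delta\times\frac12$. This proves property 1.

Let $e\ge0$ be the total length of the inner mountains minus the total width of $F$. From left to right, place:

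- an empty interval of length $e$;
- a sorted row of $S'\cup F$;
- the pieces of all mountains that are not inner.

The total width is $1-\pi$ and the height is at most $Q$.

Of the length counted in (7), at most $e$ lies outside the shadows of $S\cup F$. By (5), at most $8\nu\le\lambda$ lies in the shadows of exceptional items of $S$. So the non-exceptional items of $S\cup F$ whose shadows meet $N$ have total width at least $5\lambda-e$.

These items are all in the row, and by (N1) their rounded heights are less than $H-\ell+2\varepsilon$. The row starts at $x=e$ and is sorted by nondecreasing rounded height. Hence nothing over $(0,\lambda)$ rises above $H-\ell+2\varepsilon$. This proves property 2. ∎

### 4.6 Assembling the packing

Let $y^*=V+Q=1-a-b+\varepsilon$. Place the parts as follows.

| Part | $x$-range | $y$-range |
|---|---|---|
| $W$, stacked | $[0,1]$ | $[0,\ V]$ |
| The poles, in a sorted row | $[0,\pi]$ | $[V,\ V+1]$ |
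| $S'\cup(M\setminus M')$, by Lemma 6 | $[\pi,1]$ | $[V,\ y^*]$ |
| The slot | $[\pi,\pi+\lambda]$ | $[1-\ell+2\varepsilon,\ 1-\ell+2\varepsilon+\theta]$ |
| $M'$, by Lemma 6 | $[\pi+\lambda,\pi+\lambda+3\delta]$ | $[y^*,\ y^*+\frac12]$ |
| $\mathcal L\cup\mathcal U$, by Lemma 5 | $[\sigma,1]$ | $[y^*,\ 1+\ell+u+5\varepsilon]$ |
| $E$, stacked | $[0,1]$ | $[\frac32+6\varepsilon,\ \frac32+7\varepsilon]$ |

The region for $\mathcal L\cup\mathcal U$ has height exactly $\ell+u+a+b+4\varepsilon$, as Lemma 5 requires. We check that the parts do not overlap.

- Every part other than $W$ lies above $y=V$. For the slot, this holds because $1-\ell\ge1/2>V$.
- Every part other than $E$ lies below $y=3/2+6\varepsilon$. This follows from (4), $V<1/2$ and $y^*\le1+\varepsilon$.
- The poles, the slot, $M'$ and $\mathcal L\cup\mathcal U$ have $x$-ranges with disjoint interiors, by (1) and $\pi\le8\nu$.
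- The packing of $S'\cup(M\setminus M')$ lies to the right of the poles and below both $M'$ and $\mathcal L\cup\mathcal U$. It avoids the slot by Lemma 6, since $V+(H-\ell+2\varepsilon)=1-\ell+2\varepsilon$.

The slot and all items of $I\setminus Z$ have been placed, and each block appears intact in one of the two sorted rows. So this is a packing of $I(\omega,\theta)\setminus Z$ of height at most $3/2+7\varepsilon$. This proves Theorem 2, and with it Theorem 1. ∎

## 5. Concluding remarks

Theorem 1 and the Partition lower bound show that, unless P = NP, the infimum of the polynomial-time approximation ratios for Strip Packing is exactly $3/2$.

The same ratio $3/2+\varepsilon$ follows for minimizing the makespan of rigid parallel jobs on contiguous machines, with the number of machines given in binary. In that setting widths are integers, so rounding all $x$-coordinates down keeps a packing feasible.

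We have not optimized the dependence of the running time on $\varepsilon$, which is very large. We do not know whether the ratio $3/2$ itself can be attained.
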